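# Tree Entropy, Finite Graphs, and Stochastic Domination

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lyons showed that tree entropy increases under stochastic domination of unimodular random infinite graphs. He conjectured the same for finite graphs: if $G$ dominates $H$, then their numbers of spanning trees satisfy $\tau(G)^{1/|G|}\ge\tau(H)^{1/|H|}$. We prove this conjecture and determine when equality holds. More generally, the larger graph may be any unimodular random graph and the smaller one any hyperfinite one. The proof rests on a new representation of tree entropy by canonical vertex partitions. We also show that stochastic domination does not order expected return probabilities, which answers a question of Fontes and Mathieu.

## §1. Introduction

The number $\tau(G)$ of spanning trees of a finite graph increases when edges are added. When vertices are added too, the natural quantity to compare is $|G|^{-1}\log\tau(G)$. Its analogue for random infinite rooted graphs is the tree entropy of Lyons (2005). Using effective resistances, Lyons (2010) proved that tree entropy respects stochastic domination of unimodular measures on infinite graphs.

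That proof does not apply to finite graphs, whose Laplacians have a kernel. Lyons (2017) conjectured that nevertheless $\tau(G)^{1/|G|}\ge\tau(H)^{1/|H|}$ whenever $G$, rooted uniformly, stochastically dominates $H$, rooted uniformly. The best previous results that we know are in that paper. They cover the cases where $G$ or $H$ is transitive, where $H$ fractionally tiles $G$ (a result of Kahn), where $H$ satisfies a balance condition, and where the graphs have bounded degrees, are large, and differ noticeably in their local statistics.

We prove the conjecture in full. Our theorem also applies to random graphs that may be finite or infinite, provided the smaller one is hyperfinite. The main step is to distribute $\log\tau(G)$ among the vertices so that no vertex loses when the graph is enlarged. For this we use the canonical filtration of a Euclidean lattice, due to Stuhler (1976) and Grayson (1984). We show that for the lattice defined by effective resistance, this filtration consists of vertex partitions.

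A second question is whether the comparison of Lyons (2010) can be strengthened. The resistances used there are Laplace transforms of continuous-time return probabilities. Fontes and Mathieu asked whether the expected return probabilities themselves are ordered, for invariant random weights on a Cayley graph; see Lyons (2017, 2018). They are ordered if the group is amenable (Fontes and Mathieu (2006)) or if the monotone coupling is invariant (Aldous and Lyons (2007), extended by Lyons (2018)). We show that in general they are not.

Definitions and earlier results are collected in Section 2. The domination theorem is Theorem 3.1, and the conjecture is Corollary 3.2. They follow from the partitions of Theorem 3.3 and the representation in Theorem 3.4. Remark 3.8 describes the case that remains open. The counterexample for return probabilities is Theorem 4.1.

## §2. Background

Our graphs are connected and have positive edge weights $w$, with finite weighted degrees $D(x)$. We discard loops and merge parallel edges by adding their weights. Thus, an unweighted multigraph is a graph with positive integer weights. Write $|G|$ for the number of vertices and $\Delta=\Delta_G$ for the Laplacian.

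For finite $G$, let $\tau(G)$ be the sum over spanning trees of the product of their edge weights; it is $1$ when $|G|=1$. If $\pi$ is a partition of $V(G)$, then $|\pi|$ is its number of classes and $G/\pi$ is obtained by identifying each class to one vertex. Classes need not be connected.

Write $H\le G$ if $H$ is a subgraph of $G$ and $w_H\le w_G$ on its edges. For probability measures on rooted graphs, $\rho_1$ **stochastically dominates** $\rho_2$, written $\rho_1\succcurlyeq\rho_2$, if there is a coupling of $(G_i,o)\sim\rho_i$ in which $G_2\le G_1$ a.s., up to rooted isomorphism. For finite graphs, $G\succcurlyeq H$ refers to uniformly chosen roots.

A measure $\rho$ on rooted, possibly marked, graphs is **unimodular** if
$$\mathbf E\sum_x f(G,o,x)=\mathbf E\sum_x f(G,x,o)$$
for all non-negative isomorphism-invariant Borel $f$; see Aldous and Lyons (2007). Unimodularity is preserved by adding i.i.d. marks, by conditioning on an event that does not depend on the root, and by passing to the root's component in an equivariant subgraph. We often use the following consequence, which we call **averaging**. Given an equivariant family of disjoint finite vertex sets, replacing an equivariant function on each set by its average there does not change its expectation at the root.

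Call a unimodular $\rho$ **hyperfinite** if for each $\eta>0$, there is a random partition of $V(G)$ into finite sets, jointly unimodular with $(G,o)$, such that $o$ has a neighbor in another class with probability less than $\eta$. Examples are all unimodular measures on finite graphs, and the cluster of the root in any invariant percolation on an amenable Cayley graph.

We assume that
$$\mathbf E\log\big(1+D(o)\big)<\infty, \tag{2.1}$$
which is equivalent to the integrability hypothesis of Lyons (2010). Let $p_k(o;G)$ be the $k$-step return probability of the network random walk. The **tree entropy** of $\rho$ is
$$\mathbf h(\rho):=\mathbf E\Big[\frac{\log\tau(G)}{|G|};\ |G|<\infty\Big]+\mathbf E\Big[\log D(o)-\sum_{k\ge1}\frac{p_k(o;G)}k;\ |G|=\infty\Big].$$
For measures on infinite graphs, this is the definition of Lyons (2005).

For unimodular $\rho$, the bounded equivariant operators on $\ell^2(V(G))$ form a von Neumann algebra $\mathsf{Alg}$ with trace $\operatorname{Tr}T:=\mathbf E\,(T\mathbf 1_o,\mathbf 1_o)$. The closure of $\Delta$ from finitely supported functions is self-adjoint and affiliated with $\mathsf{Alg}$; see Section 2 of Lyons (2010).

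The **Fuglede–Kadison determinant** is $\operatorname{Det}T:=\exp\operatorname{Tr}\log|T|$. On $\mathsf{Alg}$, it is multiplicative and satisfies $\operatorname{Det}e^T=|e^{\operatorname{Tr}T}|$; see Fuglede and Kadison (1952) and Proposition 2.5 of Haagerup and Schultz (2007). The following combines Theorems 3.1 and 3.3 of Lyons (2010).

**Theorem 2.1.** *For unimodular measures on infinite graphs that satisfy (2.1), we have $\operatorname{Tr}\log^+\Delta<\infty$ and $\mathbf h(\rho)=\log\operatorname{Det}\Delta$. If $\rho_1\succcurlyeq\rho_2$ are two distinct such measures, then $\mathbf h(\rho_1)>\mathbf h(\rho_2)$, provided these entropies are finite.*

## §3. Tree Entropy

A **unit bridge** is an edge of weight $1$ whose removal disconnects the graph. Let $G^\circ$ be the component of the root after all unit bridges of $G$ are removed.

**Theorem 3.1.** *Let $\rho_1$ and $\rho_2$ be unimodular probability measures on rooted graphs, finite or infinite, with all weights at least $1$. Suppose that both satisfy (2.1) and that $\rho_2$ is hyperfinite. If $\rho_1\succcurlyeq\rho_2$, then*
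$$\mathbf h(\rho_1)\ge\mathbf h(\rho_2).$$
*If $\rho_1$ is also hyperfinite, then equality holds iff $(G^\circ,o)$ has the same law under $\rho_1$ and $\rho_2$.*

**Corollary 3.2.** *If $G$ and $H$ are finite connected multigraphs with $G\succcurlyeq H$, then*
$$\tau(G)^{1/|G|}\ge\tau(H)^{1/|H|}.$$
*Equality holds iff the 2-edge-connected component of a uniform vertex has the same law in both graphs, loops being ignored.*

The bound $1$ on the weights cannot be lowered: an edge of weight $w<1$ dominates a single vertex, yet has negative tree entropy.

The proof uses the following partitions. They resemble the principal partitions of Narayanan (1991), although our objective is not a sum over classes.

**Theorem 3.3.** *Let $G$ be a finite graph with arbitrary positive weights. For each real $t$, among the partitions that minimize*
$$\log\tau(G/\pi)-t|\pi|,$$
*there is one, $\pi_t(G)$, that is coarser than all the others. If $H\le G$ and $s\le t$, then each class of $\pi_t(H)$ lies in a class of $\pi_s(G)$. Moreover,*
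$$\int_0^\infty\big(|G|-|\pi_t(G)|\big)\,dt=\log\tau(G)-\min_\pi\log\tau(G/\pi). \tag{3.1}$$

For finite $G$, let $n_t(G,o)$ be the size of the class of $o$ in $\pi_t(G)$. For infinite $G$, let it be the supremum of $n_t(H,o)$ over finite $H\le G$ containing $o$. When the weights are at least $1$, balls are finite, and this supremum is the increasing limit along balls about $o$. Define
$$F(G,o):=\int_0^\infty\Big(1-\frac1{n_t(G,o)}\Big)\,dt.$$
Theorem 3.3 gives the pointwise inequalities
$$n_t(H,o)\le n_t(G,o)\quad\text{and}\quad F(H,o)\le F(G,o)\qquad\text{whenever }H\le G. \tag{3.2}$$

**Theorem 3.4.** *If $\rho$ is unimodular, satisfies (2.1), and has all weights at least $1$, then*
$$\mathbf h(\rho)\ge\mathbf E\,F(G,o).$$
*Equality holds if $\rho$ is hyperfinite.*

Since $F\ge0$, this also sharpens the non-negativity of tree entropy proved by Lyons (2010).

We begin the proofs with lattices. Let $V$ be a finite set, $L$ a subgroup of $\mathbb Z^V$, and $R$ a positive definite quadratic form on its real span $\mathbb RL$. Put
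$$d_R(L):=-\log\det(\text{the $R$-Gram matrix of a basis of }L),$$
with $d_R(0):=0$. Call $L$ **saturated** if $L=\mathbb Z^V\cap\mathbb RL$. When $R=R'$, the next lemma is the basic inequality of Stuhler and Grayson.

**Lemma 3.5.** *Let $L,M\subseteq\mathbb Z^V$ be subgroups with $L$ saturated. Let $R$ and $R'$ be positive definite on $\mathbb R(L+M)$ and $\mathbb RM$, respectively, with $R\le R'$ on $\mathbb RM$. Then*
$$d_R(L+M)-d_R(L)\ge d_{R'}(M)-d_{R'}(L\cap M).$$

*Proof.* The group $M/(L\cap M)\cong(L+M)/L$ is free. Choose $a_1,\dots,a_k\in M$ that project to a basis of it. By Gram–Schmidt orthogonalization, the left side equals
$$-\sum_i\log\operatorname{dist}_R^2\big(a_i,\operatorname{span}(L,a_1,\dots,a_{i-1})\big).$$
The right side is the same expression with $R'$ and $L\cap M$ in place of $R$ and $L$. These replacements can only increase each distance. ∎

*Proof of Theorem 3.3.* Let $\Lambda_G$ be the group of integer functions on $V(G)$ with sum $0$. On its span, put $R_G(a):=(\Delta_G^{-1}a,a)$. By Thomson's principle, this is the least energy of a flow with divergence $a$. Hence $R_G\le R_H$ on $\mathbb R\Lambda_H$ when $H\le G$.

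Write $d_G:=d_{R_G}$. Fix a vertex $z$. The Gram matrix of the basis $(\mathbf 1_x-\mathbf 1_z)_{x\ne z}$ is the inverse of the Laplacian with row and column $z$ deleted. The matrix-tree theorem therefore gives $d_G(\Lambda_G)=\log\tau(G)$.

For a partition $\pi$, let $\Lambda_\pi$ be generated by the vectors $\mathbf 1_x-\mathbf 1_y$ with $x,y$ in the same class. Its rank is $|G|-|\pi|$. Summing over classes identifies $\Lambda_G/\Lambda_\pi$ with $\Lambda_{G/\pi}$, and Thomson's principle identifies the quotient form with $R_{G/\pi}$. Thus,
$$d_G(L)=d_G(\Lambda_\pi)+d_{G/\pi}(L/\Lambda_\pi)\qquad(\Lambda_\pi\subseteq L\subseteq\Lambda_G). \tag{3.3}$$
In particular,
$$d_G(\Lambda_\pi)=\log\tau(G)-\log\tau(G/\pi). \tag{3.4}$$

*Optimal subgroups are nested.* Call $L\subseteq\Lambda_G$ **$t$-optimal** if it maximizes $d_G(L)-t\operatorname{rank}L$ over all subgroups. The maximum exists, because the Gram determinants in rank $k$ are squared lengths of non-zero vectors of the lattice $\bigwedge^k\Lambda_G$. Optimal subgroups are saturated, since a proper extension of finite index has larger $d_G$.

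Let $H\le G$ and $s\le t$. Let $L$ be $s$-optimal for $G$, of the largest possible rank, and let $M$ be $t$-optimal for $H$. Put
$$k:=\operatorname{rank}(L+M)-\operatorname{rank}L=\operatorname{rank}M-\operatorname{rank}(L\cap M).$$
Lemma 3.5 and the optimality of $M$ give
$$d_G(L+M)-d_G(L)\ge d_H(M)-d_H(L\cap M)\ge tk\ge sk.$$
So $L+M$ is $s$-optimal. This forces $k=0$, and then $M\subseteq L$ by saturation. The case $H=G$, $s=t$ shows that some $t$-optimal subgroup $L_t(G)$ contains all the others. The general case gives
$$L_t(H)\subseteq L_s(G). \tag{3.5}$$

*The group $L:=L_t(G)$ comes from a partition.* Multiplying the weights by $e^{-t}$, we may assume that $t=0$. Define $\pi$ by putting $x$ and $y$ in the same class when $\mathbf 1_x-\mathbf 1_y\in L$. By (3.3), we may replace $G$ by $G/\pi$. Then $L$ contains no vector $\mathbf 1_x-\mathbf 1_y$ with $x\ne y$, and we must show that $L=0$.

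Suppose instead that $k:=\operatorname{rank}L\ge1$. Let $S$ be the union of the supports of the elements of $L$, and put $m:=|S|\ge2$. The Schur complement of $\Delta_G$ onto $S$ is the Laplacian of a connected weighted graph on $S$. Its resistance form agrees with $R_G$ on sum-zero vectors supported in $S$. In the rest of this argument, $\Delta$, $D$ and $w$ refer to that graph. Let $Q$ be the orthogonal projection of $\mathbb R^S$ onto $\Delta^{-1/2}\mathbb RL$.

For an edge $e=xy$, put $b_e:=\mathbf 1_x-\mathbf 1_y$. Since $L$ is saturated, $b_e\notin\mathbb RL$. The group $L+\mathbb Zb_e$ is not optimal, so
$$1<\operatorname{dist}_{R_G}^2(b_e,\mathbb RL)=\|(I-Q)\Delta^{-1/2}b_e\|^2.$$
Multiply by $w(e)$ and sum, as in the proof of Foster's identity. Since $\sum_e w(e)b_eb_e^*=\Delta$, we obtain
$$\sum_{x\in S}D(x)=2\sum_e w(e)<2(m-1-k). \tag{3.6}$$

Next, fix $x\in S$ and write $L=L'\oplus\mathbb Za$, where $L'$ consists of the elements that vanish at $x$. Let $a'$ be the component of $a$ that is $R_G$-orthogonal to $L'$. Since $d_G(L)\ge d_G(L')$, we have $R_G(a')\le1$. Also, $a'(x)=a(x)$ is a non-zero integer. Hence
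$$1\le|a'(x)|=\big|(\Delta^{-1/2}a',\,Q\Delta^{1/2}\mathbf 1_x)\big|\le\|Q\Delta^{1/2}\mathbf 1_x\|.$$
Regard $D$ as a diagonal matrix. Since $\Delta\le2D$, it follows that
$$\sum_{x\in S}\frac1{D(x)}\le\|Q\Delta^{1/2}D^{-1/2}\|_{\mathrm{HS}}^2\le2k. \tag{3.7}$$
Now (3.6), (3.7) and the Cauchy–Schwarz inequality give
$$m^2<4k(m-1-k)\le(m-1)^2,$$
a contradiction.

*Conclusion.* We have shown that $L_t(G)=\Lambda_\pi$ for some $\pi$. By (3.4), this $\pi$ is the required coarsest minimizer, and (3.5) gives the nesting of classes. Finally, the function
$$t\mapsto\max_\pi\big[d_G(\Lambda_\pi)-t(|G|-|\pi|)\big]$$
is piecewise linear and vanishes for large $t$. Its derivative is $|\pi_t(G)|-|G|$ at all but finitely many points. Integrating gives (3.1). ∎

*Proof of Theorem 3.4.* If $G$ is finite with weights at least $1$, then $\tau(G/\pi)\ge1$ for all $\pi$. Thus $\pi_0(G)$ has a single class. Since $\sum_x1/n_t(G,x)=|\pi_t(G)|$, equation (3.1) becomes
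$$\sum_{x\in V(G)}F(G,x)=\log\tau(G). \tag{3.8}$$
Averaging proves the theorem for measures on finite graphs. We may therefore assume that $G$ is infinite a.s.

*The inequality.* Fix $\epsilon\in(0,1)$. For finitely supported real $a$, put
$$R(a):=\big((\Delta+\epsilon)^{-1}a,a\big)=\sup_f\big[2(a,f)-((\Delta+\epsilon)f,f)\big],$$
where $f$ ranges over finitely supported real functions. Then $R(a)\le\|a\|^2/\epsilon$, and $R\le R_H$ on $\mathbb R\Lambda_H$ for every finite $H\le G$.

Suppose that $U\in\mathsf{Alg}$ has determinant $1$. Multiplicativity, followed by Jensen's inequality for the spectral measure at the root, gives
$$\log\operatorname{Det}(\Delta+\epsilon)=-\log\operatorname{Det}\big(U^*(\Delta+\epsilon)^{-1}U\big)\ge-\mathbf E\log R(U\mathbf 1_o). \tag{3.9}$$
We construct a suitable $U$ by merging the partitions of balls.

Fix $\delta>0$ and integers $J,r,N,m\ge2$. Put $\ell:=r+2rN$, and let $H_x$ be the ball of radius $r$ about $x$. Independently give each vertex a uniform color in $\{1,\dots,m\}$ and a uniform label in $[0,1]$. From now on, $\mathsf{Alg}$ refers to this marked graph.

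Call $x$ **good** if its ball of radius $2\ell$ has at most $m$ vertices, all of weighted degree at most $m$, and contains no other vertex of the color of $x$. The probability $\beta$ that $o$ is not good tends to $0$ as $m\to\infty$.

Adjoin a point $\infty$, with $\mathbf 1_\infty:=0$. We maintain a partition of $V(G)\cup\{\infty\}$, starting with singletons. The class of $\infty$ has **leader** $\infty$. The other classes are **live**, and each is led by its vertex of largest label. A vertex **retires** when it ceases to be a leader. Its **parent** $v^+$ is then the leader of its new class.

Run through the levels $t=J\delta,(J-1)\delta,\dots,0$. At each level, run through the $m$ colors, and for each color perform the following step.

1. For all good $x$ of that color simultaneously, join the current partition with $\pi_t(H_x)$. Vertices that retire now do so **by merging at level $t$**.
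2. Join every live class of size at least $N$ to the class of $\infty$. Its leader retires **by force**.

After the last step, retire all remaining leaders in $V(G)$ by force, with parent $\infty$.

Before each step, every live class has fewer than $N$ vertices and is connected by jumps of length at most $2r$. Let $Z_x$ be the union of $V(H_x)$ and the live classes that meet it. Then $Z_x$ lies within distance $\ell$ of $x$. So the sets $Z_x$ used in one step are disjoint and have at most $m$ vertices each.

Put $b_v:=\mathbf 1_v-\mathbf 1_{v^+}$. We define vectors $a_v$ as follows. If $v$ retires by force, let $a_v:=b_v=\mathbf 1_v$, so that $-\log R(a_v)\ge\log\epsilon$.

Otherwise, consider the step and the good vertex $x$ at which $v$ retires. Let $L$ be generated by the vectors $\mathbf 1_y-\mathbf 1_z$ with $y,z\in Z_x\cup\{\infty\}$ in the same class before the step. This group is saturated in $\mathbb Z^{Z_x}$. Let $v_1,\dots,v_k$ be the vertices of $Z_x$ that retire by merging in this step, ordered by label. The vectors $b_{v_i}$ project to a basis of $(L+L_t(H_x))/L$. Let $a_{v_i}$ be the component of $b_{v_i}$ that is $R$-orthogonal to $L,b_{v_1},\dots,b_{v_{i-1}}$. Lemma 3.5 and the optimality of $L_t(H_x)$ give
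$$-\sum_{i=1}^k\log R(a_{v_i})=d_R\big(L+L_t(H_x)\big)-d_R(L)\ge tk. \tag{3.10}$$

Define $U\mathbf 1_v:=a_v$ and $B\mathbf 1_v:=b_v$. We check that these operators are bounded. If $a$ is supported in one of the sets $Z_x$, then taking $f=a/(2m+1)$ shows that $R(a)\ge\|a\|^2/(2m+1)$. Since $R(a_v)\le R(b_v)\le2/\epsilon$, the entries of $U$ are uniformly bounded. There are finitely many steps, so the numbers of non-zero entries in the rows and columns of $U$ and $B$ are uniformly bounded too. Hence $U,B\in\mathsf{Alg}$.

To compute $\operatorname{Det}U$, divide the retirements into finitely many stages, ordered by step, then by part 1 or 2, then by the index $i$. The final retirements form the last stage. A parent other than $\infty$ retires at a later stage than its child. Thus $B-I$ is strictly triangular with respect to the stages.

If $y$ currently has leader $z$, then following parents expresses $\mathbf 1_y-\mathbf 1_z$ as a sum of vectors $b_u$ with $u$ already retired. So $a_v-b_v$ is a combination of vectors $b_u$ from stages before that of $v$. Thus $B^{-1}U-I$ is strictly triangular in the opposite direction.

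For either of these nilpotent operators $T$, the finite series $\log(I+T)$ has zero diagonal, whence $\operatorname{Det}(I+T)=1$. Therefore $\operatorname{Det}U=1$.

Let $\theta$ be the level at which $o$ retires by merging, with $\theta:=0$ if $o$ retires by force. By (3.9), (3.10) and averaging,
$$\log\operatorname{Det}(\Delta+\epsilon)\ge\mathbf E\,\theta+\mathbf P[o\text{ retires by force}]\log\epsilon.$$
The classes removed in part 2 of the steps are finite, disjoint, and of size at least $N$. So $o$ retires in part 2 of some step with probability at most $1/N$.

After level $t$, the class of a good vertex $x$ contains its class in $\pi_t(H_x)$. By averaging, the probability that $o$ is then still a leader is at most $\mathbf E[1/n_t(H_o,o)]+\beta$. At level $0$, this is at most $1/r+\beta$, because $\pi_0(H_o)$ has one class. Consequently,
$$\log\operatorname{Det}(\Delta+\epsilon)\ge\delta\sum_{j=1}^J\Big(\mathbf E\Big[1-\frac1{n_{j\delta}(H_o,o)}\Big]-\beta-\frac1N\Big)+\Big(\frac1N+\frac1r+\beta\Big)\log\epsilon.$$
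Let $m,N,r,J\to\infty$, in that order, and then let $\delta\downarrow0$. Since $n_t$ decreases in $t$, the right side tends to $\mathbf E\,F(G,o)$. As $\epsilon\downarrow0$, the left side decreases to $\mathbf h(\rho)$ by Theorem 2.1.

*Equality for hyperfinite measures.* Take a partition as in the definition of hyperfiniteness. We may split its classes so that they are connected. Let $K$ be the graph induced on the class of $o$, let $\partial K$ be its set of vertices with a neighbor outside $K$, and let $\Delta[K]$ be the corresponding principal submatrix of $\Delta_G$.

Jensen's inequality, applied to each vector of an orthonormal eigenbasis of $\Delta[K]$, gives
$$\sum_{x\in K}\big(\log(\Delta+\epsilon)\mathbf 1_x,\mathbf 1_x\big)\le\log\det(\Delta[K]+\epsilon).$$
Averaging and letting $\epsilon\downarrow0$, we get
$$\mathbf h(\rho)\le\mathbf E\big[|K|^{-1}\log\det\Delta[K]\big]. \tag{3.11}$$

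By the matrix-tree theorem, $\det\Delta[K]$ is a sum over rooted spanning forests of $K$ whose root set $S$ lies in $\partial K$. Each contributes at most its weight times $\prod_{x\in S}D(x)$. Extend each forest to a spanning tree by adding a set $X$ of $|S|-1$ edges. This does not decrease its weight, and the tree together with $X$ and $S$ determines the rooted forest. For $0<z<1$, we have $1\le z^{|X|-|S|}$. Summing over all trees, all sets $X$ of their edges, and all $S\subseteq\partial K$ therefore gives
$$\det\Delta[K]\le\tau(K)\,(1+z)^{|K|}\prod_{x\in\partial K}\big(1+D(x)/z\big).$$
Combining this with (3.11), (3.8), (3.2) and averaging, we obtain
$$\mathbf h(\rho)\le\mathbf E\,F(G,o)+z+\mathbf E\big[\log(1+D(o)/z);\ o\in\partial K\big].$$
Let $\eta\downarrow0$, using (2.1), and then let $z\downarrow0$. ∎

For the equality condition, we need to know how $n_t$ treats bridges.

**Lemma 3.6.** *If all weights are at least $1$, then $n_t(G,o)=n_t(G^\circ,o)$ for $t>0$, and $\lim_{t\downarrow0}n_t(G,o)=|G^\circ|$.*

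*Proof.* First let $G$ be finite, and let a unit bridge $xy$ separate it into $G'$ and $G''$. Then
$$\Lambda_G=\Lambda_{G'}\oplus\mathbb Z(\mathbf 1_x-\mathbf 1_y)\oplus\Lambda_{G''}.$$
This sum is $R_G$-orthogonal, since the corresponding currents use disjoint sets of edges. Changing the sign on one summand is an isometry of the lattice, so it preserves $L_t(G)$. Being saturated, $L_t(G)$ therefore splits along this sum. Since $R_G(\mathbf 1_x-\mathbf 1_y)=1$, we get $L_t(G)=L_t(G')\oplus L_t(G'')$ for $t>0$. Repeating this proves the first assertion.

If a finite $G$ has no unit bridge, then $\tau(G/\pi)>1$ whenever $|\pi|>1$. So $\pi_t(G)$ has one class for small $t>0$, which proves the second assertion.

The infinite case follows because $G^\circ$ is the increasing union of the graphs $H^\circ$ as $H$ runs through the balls about $o$. ∎

*Proof of Theorem 3.1.* Couple the measures so that $G_2\le G_1$. By Theorem 3.4 and (3.2),
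$$\mathbf h(\rho_1)\ge\mathbf E\,F(G_1,o)\ge\mathbf E\,F(G_2,o)=\mathbf h(\rho_2).$$
All these quantities are finite by (2.1).

Now let both measures be hyperfinite. Lemma 3.6 gives $\mathbf h(\rho_i)=\mathbf E\,F(G_i^\circ,o)$, so the stated condition implies equality.

Conversely, equality forces $n_t(G_1,o)=n_t(G_2,o)$ for a.e. $t>0$, almost surely. By Lemma 3.6, a.s.
$$|G_1^\circ|=|G_2^\circ|\quad\text{and}\quad F(G_1^\circ,o)=F(G_2^\circ,o).$$
Also, $G_2^\circ\le G_1^\circ$.

On the event that these graphs are finite, they have the same vertex set. By (3.8) and averaging, the quantities $|G_i^\circ|^{-1}\log\tau(G_i^\circ)$ have equal integrals over this event. Since $\tau$ is strictly increasing in the weights, $G_1^\circ=G_2^\circ$ a.s. on this event.

Suppose that the complementary event has positive probability. Conditioned on it, the laws of $(G_i^\circ,o)$ are unimodular, hyperfinite and stochastically ordered. By Theorem 3.4, they have the same finite tree entropy. They coincide by Theorem 2.1. ∎

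**Remark 3.7.** For finite graphs with arbitrary positive weights, Theorem 3.3 shows that $G\succcurlyeq H$ implies
$$\frac{|\pi_t(G)|}{|G|}\le\frac{|\pi_t(H)|}{|H|}\qquad\text{for every }t.$$
By (3.1), the quantity $\big(\tau(G)/\min_\pi\tau(G/\pi)\big)^{1/|G|}$ therefore respects domination with no restriction on the weights.

**Remark 3.8.** Assume (2.1) and that the weights are at least $1$. Theorems 2.1 and 3.1 together show that $\rho_1\succcurlyeq\rho_2$ implies $\mathbf h(\rho_1)\ge\mathbf h(\rho_2)$ whenever $\rho_2$ is ergodic, since its graph is then a.s. finite or a.s. infinite. We have not settled the case where $\rho_2$ both gives positive probability to finite graphs and fails to be hyperfinite.

## §4. Return Probabilities

Let $P_t(o;w):=e^{-t\Delta}(o,o)$ be the return probability of the continuous-time random walk that crosses each edge $e$ at rate $w(e)$. The proof of the comparison in Theorem 2.1 shows that
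$$\int_0^\infty e^{-st}\,\mathbf E\,P_t(o;w)\,dt$$
decreases under stochastic domination for every $s>0$. We now show that the integrand need not decrease. This answers the question of Fontes and Mathieu, and hence also the more general question for unimodular measures in Section 2 of Lyons (2018).

**Theorem 4.1.** *There are a Cayley graph, a time $t>0$, and two bounded random fields $w_1,w_2$ of positive integer edge weights, each with invariant law, such that $w_1\ge w_2$ a.s. and*
$$\mathbf E\,P_t(o;w_1)>\mathbf E\,P_t(o;w_2).$$

We couple two invariant processes by means of an end of a tree. This is a low-density version of a construction that goes back to Lalley and is discussed by Mester (2013).

*Proof.* We first obtain the reversed inequality for positive operators that are not Laplacians. We then arrange that only their diagonal entries are random, and finally embed them in Laplacians.

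*Step 1.* Let $\Gamma:=\mathbb Z_2*\mathbb Z_2*\mathbb Z_2$, viewed as the 3-regular tree with distance $d$. Fix an end, and declare edges open independently with probability $q$. Let $S_1$ be the set of all endpoints of open edges. Let $S_2\subseteq S_1$ contain, for each open edge, its endpoint nearer to the fixed end.

The law of $S_1$ is invariant. Each vertex is the nearer endpoint of exactly two edges, and these pairs of edges are disjoint. So $S_2$ is Bernoulli site percolation with parameter $2q-q^2$, and its law is invariant too.

Define
$$b_x(y):=46^{-1/2}\,2^{-d(x,y)/2}\,\mathbf 1_{\{d(x,y)\le30\}}.$$
Counting vertices by their distance from $x$ shows that $\|b_x\|=1$ and that, for neighbors $x$ and $y$,
$$(b_x,b_y)=\gamma:=\frac{30\sqrt2}{46}>0.92.$$
Also, $b_x\perp b_y$ when $d(x,y)>60$. Let $B$ be the bounded operator with rows $b_x$, let $\Pi_S$ be multiplication by the indicator of $S$, and put $A_S:=3B^*\Pi_SB$.

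Let $f(s):=1-e^{-s}$. Since $f(0)=0$, the trace property gives, for invariant $S$,
$$\mathbf E\,f(A_S)(o,o)=\mathbf E\,f(3\Pi_SBB^*\Pi_S)(o,o).$$
The entry on the right lies in $[0,1]$ and vanishes unless $o\in S$.

Outside an event of probability $O(q^2)$, at most one open edge has an endpoint within distance $61$ of $o$. In that case, if $o\in S$, the block of $\Pi_SBB^*\Pi_S$ containing $o$ is $\left(\begin{smallmatrix}1&\gamma\\ \gamma&1\end{smallmatrix}\right)$ for $S=S_1$, and is $(1)$ for $S=S_2$. Using $f(s)\le\min(1,s)$ and $e^3>20$, we find
$$\begin{aligned}
\mathbf E\,f(A_{S_1})(o,o)&=\tfrac32q\,\big[f(3+3\gamma)+f(3-3\gamma)\big]+O(q^2)\le1.86\,q+O(q^2),\\
\mathbf E\,f(A_{S_2})(o,o)&=2q\,f(3)+O(q^2)\ge1.9\,q+O(q^2).
\end{aligned}$$
Fix $q>0$ small enough that
$$\mathbf E\,e^{-A_{S_1}}(o,o)>\mathbf E\,e^{-A_{S_2}}(o,o). \tag{4.1}$$

*Step 2.* Put $X:=\Gamma\times\mathbb Z_2$. On $\ell^2(X)=\ell^2(\Gamma)\oplus\ell^2(\Gamma)$, let $K_S$ be the operator with quadratic form
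$$(\phi,\psi)\mapsto6\|B\phi-\psi\|^2+6\|\Pi_S\psi\|^2.$$
The minimum of this form over $\psi$ is $(A_S\phi,\phi)$. Thus, the Schur complement of $K_S+(I\oplus0)$ onto the first summand is $I+A_S$. Also, $K_S+(I\oplus0)\ge cI$ for some $c>0$ that does not depend on $S$.

Let $J_n:=I\oplus nI$. As $n\to\infty$,
$$(I+J_nK_SJ_n)^{-1}=J_n^{-1}\big(K_S+(I\oplus n^{-2}I)\big)^{-1}J_n^{-1}\longrightarrow(I+A_S)^{-1}\oplus0$$
in norm, uniformly in $S$. Apply the continuous function on $[0,1]$ that sends $u>0$ to $e^{1-1/u}$ and $0$ to $0$. We get $e^{-J_nK_SJ_n}\to e^{-A_S}\oplus0$ in the same sense. By (4.1), we can fix $n$ so that $Q_S:=J_nK_SJ_n$ satisfies
$$\sum_{u\in\{o\}\times\mathbb Z_2}\mathbf E\,e^{-Q_{S_1}}(u,u)>\sum_{u\in\{o\}\times\mathbb Z_2}\mathbf E\,e^{-Q_{S_2}}(u,u). \tag{4.2}$$

The matrix $Q_S$ is real, symmetric and $\Gamma$-equivariant, and its entries take finitely many values. Its diagonal entries increase with $S$. Its off-diagonal entries $Q(u,v)$ do not depend on $S$, and they vanish at tree distance greater than $60$.

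*Step 3.* Define weights on $X\times\mathbb Z_2$ as follows. For each pair $u\ne v$ and each $j\in\mathbb Z_2$, place an edge of weight $|Q(u,v)|$ between $(u,j)$ and $(v,j)$ if $Q(u,v)<0$, and between $(u,j)$ and $(v,j+1)$ if $Q(u,v)>0$. Join $(u,0)$ to $(u,1)$ with weight
$$\frac12\Big(C+Q_S(u,u)-\sum_{v\ne u}|Q(u,v)|\Big),$$
where the constant $C$ is large enough to make this always positive. These weights increase with $S$.

The Laplacian preserves the functions that are even in $j$ and those that are odd in $j$. On even functions, it acts as an operator $\Delta^+$ that does not depend on $S$. On odd functions, it acts as $CI+Q_S$. The return probability to $(u,j)$ at time $1$ is therefore
$$\tfrac12e^{-\Delta^+}(u,u)+\tfrac12e^{-C}e^{-Q_S}(u,u). \tag{4.3}$$

Take $S=S_1$ and $S=S_2$, and translate both weight fields by the same independent uniform element of the middle factor of $\Gamma\times\mathbb Z_2\times\mathbb Z_2$. Each resulting field has a law invariant under this whole group, and $w_1\ge w_2$. By (4.2) and (4.3), $\mathbf E\,P_1(o;w_1)>\mathbf E\,P_1(o;w_2)$.

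Regard these as non-negative weights on the Cayley graph generated by all non-identity elements $(g,i,j)$ with $d(o,g)\le60$. Replace their finitely many values, including $0$, by nearby positive rationals, preserving their order. This changes the Laplacians by arbitrarily little in norm, so the strict inequality persists. Clearing denominators and rescaling time completes the proof. ∎

**Remark 4.2.** It follows that stochastic domination of unimodular measures need not stochastically order the expected spectral measures of their Laplacians. By Theorem 5.1 of Aldous and Lyons (2007), our two fields have no invariant monotone coupling; the first examples of that phenomenon are due to Mester (2013). Our construction uses non-amenability, and it leaves open the question of Lyons (2017) about return probabilities when both graphs are finite.
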